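\documentclass[leqno,12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{notation}{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ai}{\sqrt{-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Nakano positivity is not an algebraic condition}
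\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a vector bundle of rank two on a projective surface, defined over a number field, which is Nakano positive for one complex embedding of the field and has no semi-positively curved singular Hermitian metric for another. We also show that Nakano positivity is not Galois invariant among quotients of direct sums of very ample line bundles, although all of these are Griffiths positive. The main tool is an existence theorem which produces Nakano positive metrics from matrix-valued K\"ahler classes. As applications, we show that vanishing theorems of Demailly--Nadel--Nakano type have no converse, and that a Nakano positive bundle may have no section on any finite cover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

For a line bundle on a projective manifold, the existence of a positively curved metric is an algebraic condition. Smooth positive metrics correspond to ampleness, and singular semi-positive metrics to pseudo-effectivity. In higher rank, the curvature condition behind the vanishing of all higher adjoint cohomology is that of Nakano \cite{Nak55}. Building on \cite{DNWZ23}, Inayama \cite{Ina22} extended it to singular Hermitian metrics and proved a vanishing theorem of Demailly--Nadel--Nakano type. He also used this theorem in the opposite direction: a non-zero cohomology group excludes Nakano positive metrics with mild singularities, for instance on $T\PP^n$ \cite[Section 4]{Ina22}.

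This raises the problem of deciding which bundles carry such metrics. Ampleness is not the answer. By recent counterexamples \cite{DX26}, \cite{OAI26}, \cite{LW26} to a conjecture of Griffiths \cite{Gri69}, it does not even imply Griffiths positivity. However, Nakano positivity has much stronger algebraic consequences than ampleness. It gives vanishing after every finite pull-back, and on $\PP^n$ it forces global generation. On curves it has an algebraic description \cite{Ume73}, and its basic examples, the direct images of adjoint bundles \cite{Ber09}, \cite{IMW24}, come from algebraic geometry. One may therefore hope that a sufficiently strong algebraic condition characterizes Nakano positivity, or at least that its algebraic consequences guarantee some positively curved singular metric.

We show that both hopes fail. Two definitions are needed to state this.

\begin{definition}
A property of pairs $(X,E)$, where $E$ is a vector bundle on a complex projective manifold $X$, is {\it algebraic} if it passes from $(X,E)$ to the conjugate pair $(X^\sigma,E^\sigma)$ for every field automorphism $\sigma$ of $\C$.
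\end{definition}

Conditions on coherent cohomology, global generation, intersection numbers or stability are algebraic. They remain so if we quantify over all morphisms to $X$ and all algebraic twists.

\begin{definition}
A {\it plurisubharmonic seminorm} on a holomorphic vector bundle $F$ is a plurisubharmonic function $p:F\to[0,\infty)$ on the total space which is a seminorm on each fiber. It is {\it non-zero} if it does not vanish identically.
\end{definition}

A Griffiths semi-positive singular Hermitian metric on $E$ gives a non-zero plurisubharmonic seminorm on the dual bundle $E^\star$. So does a Nakano semi-positive singular metric in either sense of \cite{Ina22}, and so does a non-zero section of $E$. Our main result is the following.

\begin{theorem}\label{thm:main}
There exist a smooth projective surface $X$ and a vector bundle $\mathbf E$ of rank two on $X\times\mathbb A^1$, both defined over a number field $k_0\subset\C$, and non-empty open sets $U_+,U_-,U_0\subset\C$ such that the bundles $E_\lambda=\mathbf E|_{X\times\{\lambda\}}$ have the following properties.
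\begin{enumerate}
\item For $\lambda\in U_+$, $E_\lambda$ has a smooth Nakano positive metric.
\item For $\lambda\in U_-$, $E_\lambda$ has a smooth dual Nakano positive metric.
\item For $\lambda\in U_0$, $E_\lambda^\star$ has no non-zero plurisubharmonic seminorm. In particular, $E_\lambda$ has no Griffiths or Nakano semi-positive singular Hermitian metric.
\end{enumerate}
Moreover, there is an algebraic number which has a conjugate over $k_0$ in each of $U_+$, $U_-$ and $U_0$.
\end{theorem}

Thus \emph{no algebraic property is both implied by Nakano positivity and sufficient for the existence of a Griffiths semi-positive singular metric}. In particular, neither smooth nor singular Nakano positivity is algebraic. Such families exist on a finite cover of every projective manifold of dimension at least two (Proposition \ref{prop:cover}).

In Theorem \ref{thm:main} the conjugate bundle loses every kind of Hermitian positivity. Next we show that Nakano positivity can be lost by itself, in a family where all members are Griffiths positive. We write $\mathscr E(h)$ for the sheaf of holomorphic sections which are locally square integrable with respect to $h$.

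\begin{theorem}\label{thm:quot}
After enlarging $k_0$, there is an algebraic family $(F_\lambda)_{\lambda\in\mathbb A^1}$ of vector bundles on $X\times\PP^1$, defined over $k_0$, with the following properties.
\begin{enumerate}
\item Every $F_\lambda$ is a quotient of a direct sum of very ample line bundles. In particular, it is dual Nakano positive and Griffiths positive.
\item For $\lambda\in U_+$, $F_\lambda$ is Nakano positive.
\item For $\lambda\in U_0$, $F_\lambda$ has no globally Nakano semi-positive singular metric $h$ with $\mathscr E(h)=\OO(F_\lambda)$. In particular, it has no smooth Nakano semi-positive metric.
\end{enumerate}
\end{theorem}

The main step is the construction of the Nakano positive metrics. Let $S$ be a projective manifold and $C_1,\dots,C_l\subset S$ pairwise disjoint smooth hypersurfaces. Let $V$ be a Hermitian vector space, and let $P_1,\dots,P_l$ be Hermitian endomorphisms of $V$ with non-negative integer eigenvalues. We do not assume that they commute. A {\it cover of level $m$} is a finite surjective morphism $f:X\to S$ from a projective manifold such that $f^*C_k=mB_k$ for effective divisors $B_k$. For such a cover, let $G\subset V\otimes\OO_X$ be the locally free subsheaf which equals $V\otimes\OO_X$ outside $\bigcup B_k$ and satisfies
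\begin{equation}\label{eq:G}
G=\bigoplus_{j\geq0}\ker(P_k-j\,\Id)\otimes\OO_X(-jB_k)\quad\text{near }B_k.
\end{equation}

\begin{theorem}\label{thm:exist}
Let $\nu$ and $\theta_k\in c_1(\OO_S(C_k))$ be smooth closed real $(1,1)$-forms on $S$ such that
$$
\gamma=\nu\otimes\Id-\sum_k\theta_k\otimes P_k
$$
is Nakano positive. Then there is an integer $m_0>0$ with the following property. For every positive multiple $m$ of $m_0$, every cover $f:X\to S$ of level $m$ and every line bundle $M$ on $X$ with $m\,c_1(M)=f^*\{\nu\}$ in $H^2(X,\mathbb R)$, the bundle $G\otimes M$ is Nakano positive. The same statement holds for dual Nakano positivity.
\end{theorem}

The bundle $G$ depends only on the flags of $V$ defined by the $P_k$, and these move in an algebraic family. The hypothesis depends on the angles between the flags. This is where non-algebraic behavior enters.

We give two applications. The first says that cohomology cannot detect the absence of positively curved metrics. Here $\mathscr J(\Delta)$ denotes the multiplier ideal of a $\mathbb Q$-divisor $\Delta$.

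\begin{corollary}\label{cor:vanishing}
There is an ample bundle $E$ of rank two on a smooth projective surface $X$ with the following properties.
\begin{enumerate}
\item Let $g:Y\to X$ be a finite morphism from a projective manifold, $L$ a line bundle on $Y$, and $\Delta$ an effective $\mathbb Q$-divisor with $L-\Delta$ nef. Then
$$
H^q(Y,K_Y\otimes g^*E^{\otimes j}\otimes L\otimes\mathscr J(\Delta))=0\quad\text{for all }q,j\geq1.
$$
\item No pull-back of $E$ by a surjective morphism from a projective manifold has a Griffiths semi-positive singular Hermitian metric.
\end{enumerate}
\end{corollary}

The second concerns the origin of Nakano positive bundles. A positive line bundle acquires sections on a cyclic cover, and adjoint direct images are Nakano semi-positive. In rank two, Nakano positivity need not come from either source.

\begin{corollary}\label{cor:origin}
There is a Nakano positive bundle $E$ of rank two on a smooth projective surface $X$ such that, for every surjective morphism $g:Y\to X$ from a projective manifold,
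\begin{enumerate}
\item $\Hom(L,g^*E)=0$ for every pseudo-effective line bundle $L$ on $Y$, and in particular $H^0(Y,g^*E)=0$;
\item $\Hom(g_*(K_{Y/X}\otimes L),E)=0$ for every semi-ample line bundle $L$ on $Y$.
\end{enumerate}
\end{corollary}

Let us indicate what is borrowed from earlier work. Du and Xie \cite{DX26} join an ample bundle to an analytically open set of obstructed bundles inside an irreducible family, and we follow this scheme. Our obstruction uses compactness of plurisubharmonic norms, as does \cite{OAI26}. Ample bundles without semi-positive Finsler metrics were constructed by Liu and Wan \cite{LW26}. The new point is that our family contains Nakano positive members. This cannot happen on a projective space or an abelian variety (Remark \ref{rem:base}), so a different construction is required. We apply Theorem \ref{thm:exist} to a configuration of elliptic curves which Hirzebruch \cite{Hir84} used to construct ball quotients. The passage between parabolic bundles and ramified covers behind \eqref{eq:G} is standard \cite{Bis97}, \cite{BiP17}. The use of conjugation to detect transcendental properties goes back to Serre \cite{Ser64}.

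Section \ref{sec:prelim} collects preliminaries. Theorems \ref{thm:exist}, \ref{thm:main} and \ref{thm:quot} are proved in Sections \ref{sec:exist}, \ref{sec:family} and \ref{sec:quot}, respectively. Section \ref{sec:appl} contains the applications, and Section \ref{sec:problems} lists some open questions.

\section{Notation and Preliminaries}\label{sec:prelim}

\begin{notation}
Manifolds are connected, and divisors are identified with their line bundles.
\begin{itemize}
\item $dd^c=\frac{\ai}{2\pi}\partial\dbar$.
\item $\Theta(h)$ : the Chern curvature of $h$ multiplied by $\frac{\ai}{2\pi}$.
\item $h^\star$ : the dual metric on $E^\star$.
\item $[B]$ : the current of integration over a divisor $B$.
\item $E\boxtimes F$ : the external tensor product.
\end{itemize}
\end{notation}

\subsection{Smooth Hermitian metrics}
Let $\gamma=\frac{\ai}{2\pi}\sum\gamma_{a\bar b}\,dz_a\wedge d\bar z_b$ be a $(1,1)$-form with values in the endomorphisms of a Hermitian bundle, with $\gamma_{a\bar b}^*=\gamma_{b\bar a}$. Its {\it Nakano form} and {\it dual Nakano form} are the Hermitian forms
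$$
\sum_{a,b}\langle\gamma_{a\bar b}\tau_a,\tau_b\rangle\qquad\text{and}\qquad\sum_{a,b}\langle\gamma_{a\bar b}\tau_b,\tau_a\rangle
$$
on tuples $(\tau_a)$ of vectors in a fiber. We call $\gamma$ Nakano positive or dual Nakano positive if the corresponding form is positive definite. A bundle is so called if it has a smooth metric $h$ for which $\Theta(h)$ has this property. Inequalities between such forms refer to the Nakano form, or to the dual Nakano form when that is the case under discussion. A scalar form $\beta$ stands for $\beta\otimes\Id$.

Both kinds of inequality are preserved by holomorphic pull-back and by unitary conjugation. We use the following standard facts \cite[Chapter VII]{Dem}. Either kind of positivity implies Griffiths positivity, and hence ampleness. Dual Nakano positivity passes to quotients. The tensor product of a Nakano positive and a Nakano semi-positive bundle is Nakano positive. The bundle $T\PP^s$ is Nakano semi-positive.

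\begin{lemma}\label{lem:smooth}
The following statements hold for Nakano positivity and for dual Nakano positivity.
\begin{enumerate}
\item Positivity is an open condition, in the Euclidean topology, in a holomorphic family of bundles on a compact manifold.
\item On a compact manifold, an extension of positive bundles is positive.
\item Let $g:Y\to X$ be a finite morphism of projective manifolds, and let $\omega$ be a K\"ahler form on $X$ with rational class. If a bundle on $Y$ has a smooth metric $h$ with $\Theta(h)\geq\e g^*\omega$ for some $\e>0$, then it is positive. In particular, finite pull-backs of positive bundles are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend the metric smoothly to nearby members. For (2), which is due to Umemura \cite{Ume73}, multiply the extension class by a parameter and apply (1) at the split member. For (3), the class of $g^*\omega$ is ample, so $g^*\omega+dd^c\psi>0$ for some smooth $\psi$. Then $he^{-\e\psi}$ is positive.
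\end{proof}

\subsection{Singular Hermitian metrics}
A singular Hermitian metric $h$ on $E$ is {\it Griffiths semi-positive} if $|\xi|_{h^\star}$ is plurisubharmonic for every local holomorphic section $\xi$ of $E^\star$ \cite{BP08}, \cite{Rau15}. Then $h^\star$ is locally bounded, so $h$ is locally bounded below by a continuous metric.

Following \cite[Definition 1.1]{Ina22}, such a metric is {\it globally Nakano semi-positive} if H\"ormander's estimate holds with its optimal constant on every Stein open set $\Omega$ over which $E$ is trivial. More precisely, let $n=\dim\Omega$ and $q\geq1$, let $\omega$ be a K\"ahler form on $\Omega$, and let $\Psi$ be a smooth strictly plurisubharmonic function on $\Omega$. Then every $\dbar$-closed $L^2$ form $\alpha$ of type $(n,q)$ must be equal to $\dbar u$ with
\begin{equation}\label{eq:hormander}
\int_\Omega|u|_h^2e^{-\Psi}dV_\omega\leq\int_\Omega\big\langle[\ai\partial\dbar\Psi,\Lambda_\omega]^{-1}\alpha,\alpha\big\rangle_he^{-\Psi}dV_\omega,
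\end{equation}
provided the right-hand side is finite. Smooth Nakano semi-positive metrics satisfy this condition.

\begin{lemma}\label{lem:seminorm}
Let $F$ be a holomorphic vector bundle on a complex manifold $X$.
\begin{enumerate}
\item If $p$ is a non-zero plurisubharmonic seminorm on $F$, then $\log p$ is plurisubharmonic.
\item Let $\kappa$ be a locally bounded measurable field of semi-positive Hermitian forms on $F$, such that $dd^c|\xi|^2_\kappa\geq0$ as a current for every local holomorphic section $\xi$. Then $|\cdot|_\kappa$ agrees almost everywhere with a plurisubharmonic seminorm.
\item Let $Z\subsetneq X$ be an analytic subset. A plurisubharmonic seminorm on $F|_{X\setminus Z}$ extends to one on $F$ if it is locally bounded near $F|_Z$, or if $Z$ has codimension at least two.
\item Let $g:Y\to X$ be a surjective morphism of projective manifolds. If $g^*F$ has a non-zero plurisubharmonic seminorm, then so does $F$.
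\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to see that $p\,|e^u|$ is plurisubharmonic for every local holomorphic function $u$ on the total space. This follows from $p(\xi)|e^{u(\xi)}|=p(e^{u(\xi)}\xi)$.

(2) As in \cite{BP08}, convolve $\kappa$ with radial kernels in a local trivialization. The resulting smooth forms $\kappa_\e$ satisfy the same hypothesis. Tangent vectors to graphs of sections are dense, so $|\cdot|^2_{\kappa_\e}$ is plurisubharmonic on the total space. By the argument in (1), so are its logarithm and its square root. Testing on constant sections shows that $\kappa_\e$ decreases as $\e\downarrow0$, with limit equal to $\kappa$ almost everywhere. The limits glue, because plurisubharmonic functions which agree almost everywhere are equal.

(3) In both cases $p$ extends as a plurisubharmonic function, by taking upper limits. In a local trivialization the seminorms $p(x',\cdot)$ are uniformly Lipschitz. Hence the extension equals $\limsup_{x'\to x,\ x'\notin Z}p(x',\xi)$ at a point $(x,\xi)$ with $x\in Z$. This is a seminorm in $\xi$.

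(4) Over the regular values of $g$, put $p'(x,\xi)=\max_{g(y)=x}p(y,\xi)$. This function is upper semi-continuous because $g$ is proper. It satisfies the sub-mean value inequality, as one sees by using a local section of $g$ through a point where the maximum is attained. It is non-zero, since $p$ cannot vanish almost everywhere. It is locally bounded on $F$, so (3) applies.
\end{proof}

By (2), a Griffiths semi-positive singular metric on $E$ gives a non-zero plurisubharmonic seminorm on $E^\star$.

\subsection{Covers and conjugates}
We use Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz04}. Given a simple normal crossing divisor $\sum D_i$ on a smooth projective variety $S$ and an integer $e>0$, there is a finite surjective morphism $f:X\to S$, with $X$ smooth, such that $f^*D_i=eD_i'$ for effective divisors $D_i'$. The construction works over any algebraically closed field of characteristic zero.

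If a family $(E_\lambda)_{\lambda\in\mathbb A^1}$ on $X$ is defined over $k_0\subset\C$ and $\sigma$ fixes $k_0$, then $(X^\sigma,E_\lambda^\sigma)\cong(X,E_{\sigma(\lambda)})$.

\begin{lemma}\label{lem:galois}
Let $k_0\subset\C$ be a number field not contained in $\mathbb R$. Let $k$ be a finite extension of $k_0$, with $k_0$-embeddings $\sigma_1,\dots,\sigma_d:k\to\C$. For any non-empty open sets $U_1,\dots,U_d\subset\C$, there is $\lambda\in k$ with $\sigma_i(\lambda)\in U_i$ for all $i$.
\end{lemma}

\begin{proof}
Since $k_0$ is dense in $\C$, the field $k$ is dense in $k\otimes_{k_0}\C\cong\C^d$.
\end{proof}

\section{Nakano positive metrics from matrix-valued K\"ahler classes}\label{sec:exist}

In this section we prove Theorem \ref{thm:exist}. The class of $\gamma$ provides a matrix-valued potential $u$, and to first order in $1/m$ the metric $e^{-u/m}$ has the curvature we want. However, this metric does not extend to $G$, because $u$ does not commute with $P_k$ near $C_k$. We first remove the non-commuting part of $u$ there, with little loss of positivity.

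\begin{proof}[Proof of Theorem \ref{thm:exist}]
We treat both kinds of positivity at once. Fix a K\"ahler form $\omega$ on $S$ with rational class such that $\gamma\geq4\omega$. Choose a metric on $\OO_S(C_k)$ with curvature $\theta_k$, and let $\varphi_k$ be the logarithm of the squared norm of the canonical section. We may assume $\varphi_k\leq0$. On $S^\circ=S\setminus\bigcup C_k$ we have $dd^c\varphi_k=-\theta_k$. Hence
$$
u=\sum_k\varphi_kP_k\qquad\text{satisfies}\qquad\nu+dd^cu=\gamma\quad\text{on }S^\circ.
$$

\smallskip
{\it Step 1. Decomposition near $C_k$.}
Choose $T_0>0$ such that the neighborhoods $N_k=\{\varphi_k<-T_0\}$ of $C_k$ have disjoint closures. The function $u-\varphi_kP_k$ is smooth near $\overline{N_k}$. Write it as $v_k+w_k$, where
$$
v_k=\frac1{2\pi}\int_0^{2\pi}e^{\ai sP_k}(u-\varphi_kP_k)e^{-\ai sP_k}\,ds.
$$
Both $v_k$ and $w_k$ are Hermitian and smooth near $\overline{N_k}$, and $v_k$ commutes with $P_k$. Averaging the inequality $\gamma\geq4\omega$ in the same way gives $\nu+dd^c(\varphi_kP_k+v_k)\geq4\omega$. Taking convex combinations with $\gamma\geq4\omega$, we obtain
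\begin{equation}\label{eq:convex}
\nu+dd^c(\varphi_kP_k+v_k)+c\,dd^cw_k\geq4\omega\quad\text{on }N_k\setminus C_k,\qquad0\leq c\leq1.
\end{equation}

\smallskip
{\it Step 2. Removing $w_k$.}
Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. For an integer $T>T_0$, put
$$
\chi_k=\chi(\varphi_k/T),\qquad u_T=u-\sum_k(1-\chi_k)w_k,\qquad\beta_k=\frac{\ai}{2\pi T^2}\,\partial\varphi_k\wedge\dbar\varphi_k\geq0.
$$
Then $u_T=u$ outside $\bigcup N_k$, and $u_T=\varphi_kP_k+v_k+\chi_kw_k$ on $N_k\setminus C_k$. We have $dd^c(\chi_kw_k)=\chi_k\,dd^cw_k+e_k$, where
$$
e_k=\frac{\ai\,\chi'}{2\pi T}\big(\partial\varphi_k\wedge\dbar w_k+\partial w_k\wedge\dbar\varphi_k\big)+\chi''\beta_k\otimes w_k-\frac{\chi'}T\,\theta_k\otimes w_k.
$$
Here $\chi'$ and $\chi''$ are evaluated at $\varphi_k/T$, so $e_k$ is supported in $\Sigma_k=\{-2T\leq\varphi_k\leq-T\}$.

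The Nakano form of the first term is
$$
2\chi'\operatorname{Re}\sum_b\Big\langle\frac{\partial w_k}{\partial\bar z_b}\tau',\tau_b\Big\rangle,\qquad\tau'=\frac1T\sum_a\frac{\partial\varphi_k}{\partial z_a}\tau_a,
$$
and $|\tau'|^2$ is the Nakano form of $\beta_k$. The same formulas, with $z$ and $\bar z$ interchanged, give the dual Nakano forms. Since $w_k$ is bounded in $C^1$, the Cauchy--Schwarz inequality gives a constant $K$, independent of $T$, such that
\begin{equation}\label{eq:error}
e_k\geq-\Big(1+\frac KT\Big)\omega-K\beta_k\quad\text{on }\Sigma_k.
\end{equation}
To absorb the last term we use the scalar function $\rho=e^2K\sum_ke^{\varphi_k/T}$. On $S^\circ$,
$$
dd^c\rho=e^2K\sum_ke^{\varphi_k/T}\Big(\beta_k-\frac{\theta_k}T\Big)\geq K\sum_k\mathbf 1_{\Sigma_k}\beta_k-\frac{K'}T\,\omega,
$$
with $K'$ independent of $T$. Fix $T\geq K+K'$. By \eqref{eq:convex} with $c=\chi_k$ and by \eqref{eq:error},
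\begin{equation}\label{eq:linear}
\nu+dd^c\rho+dd^cu_T\geq2\omega\quad\text{on }S^\circ.
\end{equation}

\smallskip
{\it Step 3. Exponentiation.}
For $\e>0$, let $H_\e=\exp(-\e u_T)$, regarded as the metric $\langle H_\e\cdot,\cdot\rangle$ on the trivial bundle $S^\circ\times V$. Put
$$
R_\e=H_\e^{1/2}\,\Theta(H_\e)\,H_\e^{-1/2},\qquad\text{where}\quad\Theta(H_\e)=\frac{\ai}{2\pi}\dbar(H_\e^{-1}\partial H_\e).
$$
Comparing $\Theta(H_\e)$ with a scalar form, using the metric $H_\e$, is equivalent to comparing $R_\e$ with it, using the fixed metric of $V$. We claim that
\begin{equation}\label{eq:taylor}
R_\e=\e\,dd^cu_T+O(\e^2)\quad\text{uniformly on }S^\circ,
\end{equation}
where the error is measured by $\omega$ and the fixed metric of $V$.

On the compact set where all $\varphi_k\geq-2T$, this is Taylor's formula in $\e$. On $\{\varphi_k<-2T\}\setminus C_k$ we have $u_T=\varphi_kP_k+v_k$. There $H_\e$ is the orthogonal sum of the metrics $e^{-\e j\varphi_k}e^{-\e v_k}$ on the constant subbundles $\ker(P_k-j\,\Id)$. Hence
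$$
R_\e=\e\,dd^c\varphi_k\otimes P_k+e^{-\e v_k/2}\,\Theta(e^{-\e v_k})\,e^{\e v_k/2}.
$$
Since $v_k$ is smooth near $\overline{N_k}$, Taylor's formula applies to the last term. This proves \eqref{eq:taylor}.

By \eqref{eq:linear} and \eqref{eq:taylor}, there is a multiple $m_0$ of $T$ such that
\begin{equation}\label{eq:nonlinear}
\Theta(e^{-\e\rho}H_\e)+\e\nu\geq\e\omega\quad\text{on }S^\circ\qquad\text{for }0<\e\leq1/m_0.
\end{equation}

\smallskip
{\it Step 4. Extension on the cover.}
Let $m$, $f$ and $M$ be as in the statement, and put $\e=1/m$. By the $\partial\dbar$-lemma, $M$ has a smooth metric $h_M$ with curvature $\e f^*\nu$. Define
$$
h=f^*(e^{-\e\rho}H_\e)\otimes h_M\quad\text{on }(G\otimes M)|_{f^{-1}(S^\circ)}.
$$
Near a point of $B_k$, let $y$ be a local equation of $B_k$. Then $f^*\varphi_k=m\log|y|^2+a$ with $a$ smooth. Therefore $f^*e^{\varphi_k/T}=|y|^{2m/T}e^{a/T}$ is smooth, because $T$ divides $m$. So $f^*\rho$ is smooth on $X$.

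By \eqref{eq:G}, a local section of $G$ has the form $s=\sum_jy^js_j$, where $s_j$ is holomorphic with values in $\ker(P_k-j\,\Id)$. Its squared norm is
$$
\langle(f^*H_\e)s,s\rangle=\sum_je^{-\e ja}\big\langle e^{-\e f^*v_k}s_j,s_j\big\rangle.
$$
Thus $h$ extends to a smooth positive definite metric on $G\otimes M$. By \eqref{eq:nonlinear} and continuity, $\Theta(h)\geq\e f^*\omega$ on $X$. Lemma \ref{lem:smooth} (3) completes the proof.
\end{proof}

\section{A family of bundles of rank two}\label{sec:family}

In this section we prove Theorem \ref{thm:main}. Put $\zeta=e^{\pi\ai/3}$ and $V=\C^2$. For $\lambda\in\C$, consider the linear forms
$$
\eta_1=z_1,\qquad\eta_2=z_2,\qquad\eta_3=z_1-z_2,\qquad\eta_4=z_1-\lambda z_2
$$
on $V$. Both $\zeta$ and $1-\zeta$ are units of $\mathbb Z[\zeta]$. Hence, for $\lambda=\zeta$ or $\bar\zeta$, the determinant of any two distinct $\eta_k$ is a unit, and in particular has absolute value one.

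\subsection{Four lines in a plane}
The next lemma is the well-known fact that the vertices of a regular tetrahedron form a $2$-design in $\PP^1$ (see \cite{RBSC04}).

\begin{lemma}\label{lem:tetra}
Let $\lambda\in\{\zeta,\bar\zeta\}$, and give $V$ the norm $|v|^2=\frac12\sum_k|\eta_k(v)|^2$. Let $P_k$ be the orthogonal projection onto $(\ker\eta_k)^\perp$. Then $\langle P_kv,v\rangle=|\eta_k(v)|^2$, $\sum_kP_k=2\,\Id$, and
\begin{equation}\label{eq:tetra}
\sum_k|(\eta_k\otimes\eta_k)\tau|^2\leq\frac23\sum_k|(\eta_k\otimes\Id)\tau|^2\quad\text{for all }\tau\in V\otimes V.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta_k=\langle\cdot,x_k\rangle$ with $x_k\in V$. The definition of the norm gives $\sum_j|\langle v,x_j\rangle|^2=2|v|^2$, and hence $\sum_j|x_j|^2=4$. The number
$$
d=|x_j\wedge x_k|^2=|x_j|^2|x_k|^2-|\langle x_j,x_k\rangle|^2
$$
is the same for all $j\neq k$. Summing over $j$ gives $3d=2|x_k|^2$. Therefore $|x_k|=1$, $d=2/3$, and $|\langle x_j,x_k\rangle|^2=1/3$ for $j\ne k$. The first two assertions follow.

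Let $\Pi$ be the sum of the orthogonal projections onto the four vectors $x_k\otimes x_k$. Its image lies in the three-dimensional space of symmetric tensors. We have $\operatorname{tr}\Pi=4$ and $\operatorname{tr}\Pi^2=4+12/9=4^2/3$. By the equality case of the Cauchy--Schwarz inequality, the three eigenvalues of $\Pi$ on that space equal $4/3$. So the left-hand side of \eqref{eq:tetra} is at most $\frac43|\tau|^2$. The sum on the right-hand side equals $2|\tau|^2$.
\end{proof}

\subsection{The Nakano positive members}
Let $A=(\C/\mathbb Z[\zeta])^2$, and let $\xi_1,\dots,\xi_4$ be the forms $\eta_1,\dots,\eta_4$ for $\lambda=\zeta$. They define homomorphisms $A\to\C/\mathbb Z[\zeta]$, with kernels $D_1,\dots,D_4$. Any two of these homomorphisms give an automorphism of $A$. Thus the $D_k$ are elliptic curves, any two of which meet transversally and only at the origin:
$$
D_k^2=0,\qquad D_j\cdot D_k=1\quad(j\ne k).
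$$
This is the configuration of \cite{Hir84}. The class of $D_k$ contains $\omega_k=c\,\frac{\ai}{2\pi}\,d\xi_k\wedge d\bar\xi_k$, with $c>0$ independent of $k$. The form $\omega_A=\sum_k\omega_k$ is K\"ahler.

Write $\xi_k=\sum_a\xi_{ka}z_a$. The Nakano form of $\omega_k\otimes P_k$ is $c\,|\eta_k(\sum_a\xi_{ka}\tau_a)|^2$. Its dual Nakano form is $c\,|\eta_k(\sum_a\overline{\xi_{ka}}\tau_a)|^2$. The coefficients of $\eta_k$ are $\xi_{ka}$ for $\lambda=\zeta$, and $\overline{\xi_{ka}}$ for $\lambda=\bar\zeta$. Hence \eqref{eq:tetra} says that
\begin{equation}\label{eq:twothirds}
\sum_k\omega_k\otimes P_k\leq\frac23\,\omega_A
\end{equation}
in the sense of Nakano for $\lambda=\zeta$, and in the dual Nakano sense for $\lambda=\bar\zeta$.

Let $\pi:S\to A$ be the blow-up of the origin, with exceptional curve $R$. The strict transforms $C_k=\pi^*D_k-R$ are pairwise disjoint, and $R+\sum C_k$ has simple normal crossings. Fix a rational number $t$ with
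\begin{equation}\label{eq:t}
\frac23<t<\frac12+\frac1{2\sqrt3},
\end{equation}
for example $t=3/4$. For a suitable smooth form $\theta_R\in c_1(\OO_S(R))$ and every small rational $\delta>0$, the form $(t-\frac23)\pi^*\omega_A-\delta\theta_R$ is K\"ahler. Fix such a $\delta$, and put
$$
N=t\,\pi^*\sum_kD_k-(2+\delta)R=t\sum_kC_k+(4t-2-\delta)R.
$$
The classes of $N$ and $C_k$ contain $\nu=t\pi^*\omega_A-(2+\delta)\theta_R$ and $\theta_k=\pi^*\omega_k-\theta_R$, respectively. From $\sum P_k=2\,\Id$ and \eqref{eq:twothirds} we get
$$
\nu-\sum_k\theta_k\otimes P_k=\pi^*\Big(t\omega_A-\sum_k\omega_k\otimes P_k\Big)-\delta\theta_R\geq\Big(t-\frac23\Big)\pi^*\omega_A-\delta\theta_R>0.
$$
So Theorem \ref{thm:exist} applies in the sense of Nakano for $\lambda=\zeta$, and in the dual Nakano sense for $\lambda=\bar\zeta$. Let $m$ be a common multiple of the two resulting integers $m_0$.

Let $e$ be a common denominator of $t$ and $\delta$. The surface $S$ and the curves $R$, $C_k$ are defined over $\overline{\mathbb Q}$. Kawamata's lemma gives a finite cover $f:X\to S$ over $\overline{\mathbb Q}$, with $X$ smooth, such that $f^*R$ and all $f^*C_k$ are divisible by $me$. Then
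$$
B_k=\frac1mf^*C_k\qquad\text{and}\qquad M=\frac1mf^*N
$$
are integral divisors. We define
\begin{equation}\label{eq:family}
E_\lambda=M\otimes\ker\Big(V\otimes\OO_X\xrightarrow{\ (\eta_1,\dots,\eta_4)\ }\bigoplus_k\OO_{B_k}\Big).
\end{equation}
The $B_k$ are disjoint, and no $\eta_k$ is ever the zero form. So near $B_k$ the kernel is $\OO\oplus\OO(-B_k)$ in a basis of $V$ which locally depends regularly on $\lambda$. Therefore \eqref{eq:family} defines a vector bundle $\mathbf E$ on $X\times\mathbb A^1$ with restrictions $E_\lambda$. All these objects are defined over a number field $k_0\ni\zeta$.

For $\lambda=\zeta,\bar\zeta$, the kernel in \eqref{eq:family} is the sheaf $G$ of \eqref{eq:G}. Theorem \ref{thm:exist} and Lemma \ref{lem:smooth} (1) give the following.

\begin{proposition}\label{prop:good}
The bundle $E_\lambda$ is Nakano positive for $\lambda$ near $\zeta$, and dual Nakano positive for $\lambda$ near $\bar\zeta$.
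\end{proposition}

\subsection{The members without singular metrics}
As $\lambda\to0$, the four lines $\ker\eta_k$ collapse in two pairs after a suitable change of basis. We show that this is incompatible with a plurisubharmonic seminorm.

\begin{lemma}\label{lem:notpsef}
For $j\neq k$, the divisor $M-B_j-B_k$ is not pseudo-effective.
\end{lemma}

\begin{proof}
Put $\Lambda=t\sum_iD_i-D_j-D_k$. Then $m(M-B_j-B_k)=f^*(\pi^*\Lambda-\delta R)$. By \eqref{eq:t},
$$
\Lambda^2=(4t-2)^2-2t^2-2(1-t)^2=3(2t-1)^2-1<0.
$$
So $\Lambda$ is not nef, and $\Lambda\cdot\Gamma<0$ for some curve $\Gamma\subset A$. Every curve on an abelian surface is nef. Thus $f^*\pi^*\Gamma$ is a nef divisor having negative intersection with $M-B_j-B_k$.
\end{proof}

\begin{proposition}\label{prop:bad}
If $|\lambda|>0$ is small enough, then $E_\lambda^\star$ has no non-zero plurisubharmonic seminorm.
\end{proposition}

\begin{proof}
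Fix a smooth metric on $M$, with curvature $\theta$. Through the inclusion $E_\lambda\subset V\otimes M$, each $\eta\in V^\star$ defines a section $\tilde\eta$ of $E_\lambda^\star\otimes M$. These sections generate the bundle outside $\bigcup B_k$, and $\tilde\eta_k$ is divisible by the canonical section of $\OO(B_k)$.

Let $p$ be a non-zero plurisubharmonic seminorm on $E_\lambda^\star$. Let $p_\eta:X\to[0,\infty)$ be the length of $\tilde\eta$, measured by $p$ and the metric of $M$. By Lemma \ref{lem:seminorm} (1), the function $\log p_\eta^2$ is $\theta$-plurisubharmonic or identically $-\infty$. If $p_{\eta_k}\not\equiv0$, then
\begin{equation}\label{eq:pole}
\theta+dd^c\log p_{\eta_k}^2\geq[B_k].
\end{equation}
The formula $\|\eta\|=\sup_Xp_\eta$ defines a seminorm on $V^\star$. It is non-zero, since otherwise $p$ would vanish almost everywhere.

We distinguish two cases. If $\|z_1\|\geq|\lambda|^{1/2}\|z_2\|$, then $\|\eta_1\|>0$ and $\|\eta_4-\eta_1\|\leq|\lambda|^{1/2}\|\eta_1\|$. Otherwise $\|\eta_2\|>0$ and $\|\eta_3+\eta_2\|\leq|\lambda|^{1/2}\|\eta_2\|$. After rescaling $p$, we therefore find $(j,k)\in\{(1,4),(2,3)\}$ such that
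\begin{equation}\label{eq:close}
\sup_Xp_{\eta_j}=1,\qquad|p_{\eta_j}-p_{\eta_k}|\leq|\lambda|^{1/2}\quad\text{on }X.
\end{equation}

Suppose that such seminorms exist for a sequence of non-zero $\lambda\to0$. We may assume that $(j,k)$ is constant along the sequence. By \eqref{eq:close}, the suprema of the $\theta$-plurisubharmonic functions $\log p_{\eta_j}^2$ and $\log p_{\eta_k}^2$ tend to $0$. By compactness, along a subsequence both converge in $L^1$ and almost everywhere to $\theta$-plurisubharmonic functions. The two limits are the same function $\psi$, again by \eqref{eq:close}.

By \eqref{eq:pole}, the current $\theta+dd^c\psi$ dominates both $[B_j]$ and $[B_k]$. These have disjoint supports, so $\theta+dd^c\psi-[B_j]-[B_k]\geq0$. This contradicts Lemma \ref{lem:notpsef}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take for $U_+$ and $U_-$ small discs around $\zeta$ and $\bar\zeta$, and for $U_0$ a small punctured disc around $0$. Then (1), (2) and (3) are Propositions \ref{prop:good} and \ref{prop:bad}. For the last assertion, apply Lemma \ref{lem:galois} to a cubic extension of $k_0$.
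\end{proof}

\begin{remark}\label{rem:chern}
The Chern classes of $E_\lambda$ are those of $(M-B_1-B_4)\oplus(M-B_2-B_3)$. With $x=(2t-1)^2\in(\frac19,\frac13)$, this gives
$$
\frac{c_1(E_\lambda)^2}{c_2(E_\lambda)}=\frac{12x-4\delta^2}{3x+1-\delta^2}.
$$
So the ratios which occur in Theorem \ref{thm:main} are dense in the interval $[1,2]$. Recall that every ample bundle of rank two on a surface satisfies $c_1^2>c_2>0$.
\end{remark}

\begin{remark}\label{rem:base}
Let $E$ be Nakano positive on $\PP^n$. By Nakano's vanishing theorem $E$ is $0$-regular, and hence globally generated. If $E$ is Nakano positive on an abelian variety, then $E\otimes P$ has no higher cohomology for any $P\in\operatorname{Pic}^0$. By Fourier--Mukai inversion, $h^0(E)>0$. In both cases every conjugate of $E$ has a non-zero section, so Theorem \ref{thm:main} has no analogue on these manifolds.
\end{remark}

\section{Quotients of sums of very ample line bundles}\label{sec:quot}

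In this section we prove Theorem \ref{thm:quot}. We realize $E_\lambda$ as an adjoint direct image of a very positive bundle on $X\times\PP^1$. Let $\pr:X\times\PP^1\to X$ be the projection, and write $K_{\PP^1}$ also for its relative canonical bundle.

We need a positivity statement for direct images. For smooth metrics it follows from \cite{Ber09} and \cite{MT08}, and for line bundles see \cite{IMW24}. Our proof uses the localization of weights from \cite{DNWZ23}; compare also \cite{Mat26}.

\begin{lemma}\label{lem:direct}
Let $X$ be a complex surface and $F$ a vector bundle on $X\times\PP^1$. Assume that $K_{\PP^1}\otimes F$ has vanishing $H^1$ on every fiber of $\pr$, and that the vector bundle $E=\pr_*(K_{\PP^1}\otimes F)$ is non-zero. If $F$ has a globally Nakano semi-positive singular metric $h$ with $\mathscr E(h)=\OO(F)$, then $E^\star$ has a non-zero plurisubharmonic seminorm.
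\end{lemma}

\begin{proof}
A vector $b\in E_x$ is an $F$-valued holomorphic $1$-form $\hat b$ on $\{x\}\times\PP^1$. Put $|b|_H^2=\int_{\PP^1}|\hat b|_h^2$. Since $\mathscr E(h)=\OO(F)$, the metric $H$ is locally integrable. It is also locally bounded below by a continuous metric. So its dual $\kappa=H^\star$ is locally bounded, and positive definite almost everywhere. By Lemma \ref{lem:seminorm} (2), it suffices to show that $dd^c|\xi_0|_\kappa^2\geq0$ for every local holomorphic section $\xi_0$ of $E^\star$.

Work in a coordinate chart on which $E$ is trivialized and $\xi_0$ is defined. Let $\Delta\times\Delta'$ be a relatively compact bidisc with coordinates $(z_1,z_2)$. Subscripts $1$ and $\bar1$ denote $\partial/\partial z_1$ and $\partial/\partial\bar z_1$, and integrals are taken with respect to Lebesgue measure. Let $\psi(z_1)$ be a smooth strictly subharmonic function on $\C$.

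\smallskip
{\it Step 1.} Let $a(z_1)$ be a smooth section of $E$ which is independent of $z_2$ and has compact support in $\Delta$ as a function of $z_1$. We claim that there is a smooth section $b$ of $E$ on $\Delta\times\Delta'$ with $b_{\bar1}=a$ and
\begin{equation}\label{eq:step1}
\int_{\Delta\times\Delta'}|b|_H^2e^{-\psi}\leq\int_{\Delta\times\Delta'}\frac{|a|_H^2}{\psi_{1\bar1}}e^{-\psi}.
\end{equation}
Choose $b_0(z_1)$, smooth on $\C$, with $(b_0)_{\bar1}=a$. The set $\Omega=\Delta\times\Delta'\times\C\subset X\times\PP^1$ is Stein and contractible, so $F$ is trivial on it. Let $y$ be the coordinate on $\C$. Apply \eqref{eq:hormander} with the Euclidean metric to
$$
\alpha=\dbar(\hat b_0\wedge dz_1\wedge dz_2),\qquad\Psi=\psi+\e\big(|z_2|^2+\log(1+|y|^2)\big).
$$
The only antiholomorphic differential occurring in $\alpha$ is $d\bar z_1$. So the right-hand side of \eqref{eq:hormander} is at most that of \eqref{eq:step1}, for all $\e>0$. Let $\e\downarrow0$. By weak compactness and monotone convergence, we obtain a solution of $\dbar u=\alpha$ satisfying the same bound with the weight $\psi$.

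The form $u-\hat b_0\wedge dz_1\wedge dz_2$ is holomorphic and square integrable, so it extends across $y=\infty$. Hence $u=\hat b\wedge dz_1\wedge dz_2$ with $b-b_0$ holomorphic. This proves the claim.

\smallskip
{\it Step 2.} Let $\xi(z_1)$ be a smooth compactly supported function on $\Delta$ with values in the fiber of $E^\star$. For every $z_2\in\Delta'$ we have $\int_\Delta\xi(a)=-\int_\Delta\xi_{\bar1}(b(\cdot,z_2))$. Average over $z_2$, and use the Cauchy--Schwarz inequality and \eqref{eq:step1}. We obtain
\begin{equation}\label{eq:step2}
\Big|\int_\Delta\xi(a)\Big|^2\leq\int_\Delta\frac{|a|_H^2}{\psi_{1\bar1}}e^{-\psi}\cdot\int_\Delta|\xi_{\bar1}|_\kappa^2e^\psi,
\end{equation}
where $H$ and $\kappa$ are replaced by their averages over $\Delta'$. The same holds for every smaller disc in place of $\Delta'$.

Almost every $z_2$ is a Lebesgue point of the $L^1(\Delta)$-valued functions $z_2\mapsto H(\cdot,z_2)$ and $z_2\mapsto\kappa(\cdot,z_2)$. Fix such a point, and shrink the disc to it. Then \eqref{eq:step2} holds on the slice $\Delta\times\{z_2\}$, for all $a$, $\xi$ and $\psi$. By dominated convergence it extends to bounded measurable $a$. Take for $a$ the vector dual to $\xi$ with respect to $\kappa$, multiplied by $\psi_{1\bar1}e^\psi$. This gives
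\begin{equation}\label{eq:step2b}
\int_\Delta\psi_{1\bar1}|\xi|_\kappa^2e^\psi\leq\int_\Delta|\xi_{\bar1}|_\kappa^2e^\psi.
\end{equation}

\smallskip
{\it Step 3.} Let $w=|\xi_0|_\kappa^2$ on this slice; it is a bounded function. Let $\chi$ be a real cut-off function on $\Delta$, equal to $1$ on a smaller disc $\Delta_0$. In \eqref{eq:step2b} take $\psi=|z_1-z|^2/\e$ and $\xi=\chi e^{-\psi}\xi_0$, where $z$ ranges over a compact subset of $\Delta_0$. Since $(e^{-\psi})_{1\bar1}=(|\psi_{\bar1}|^2-\psi_{1\bar1})e^{-\psi}$, we get
$$
0\leq\int_\Delta w\,\big(|\chi_{\bar1}-\chi\psi_{\bar1}|^2-\chi^2\psi_{1\bar1}\big)e^{-\psi}=\int_\Delta w\,(e^{-\psi})_{1\bar1}+O(e^{-c/\e})
$$
for some $c>0$, uniformly in $z$. After division by $\pi\e$, the last integral is the derivative $\partial^2/\partial z\partial\bar z$ of a Gaussian regularization of $w$. Letting $\e\to0$ shows that $w_{1\bar1}\geq0$ on $\Delta_0$.

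By Fubini's theorem, $(|\xi_0|_\kappa^2)_{1\bar1}\geq0$ as a distribution on $\Delta\times\Delta'$. This holds after any linear change of coordinates, so $dd^c|\xi_0|^2_\kappa\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
Let $L_0$ be a very ample line bundle on $X$. By Serre's theorem, there is a positive power $L$ of $L_0$ such that $\mathbf E\otimes L\otimes L_0^{-1}$ is globally generated on $X\times\mathbb A^1$. Embed $X\subset\PP^s$ by $L$, and consider the Euler sequences
$$
0\to\OO_X\to L^{\oplus(s+1)}\to T\PP^s|_X\to0,\qquad0\to\OO_{\PP^1}\to\OO(1)^{\oplus2}\to\OO(2)\to0.
$$
The tensor product of the two inclusions defines a vector bundle $Q$ on $X\times\PP^1$:
\begin{equation}\label{eq:Q}
0\to\OO\to L^{\oplus(s+1)}\boxtimes\OO(1)^{\oplus2}\to Q\to0.
\end{equation}
We put $F_\lambda=\pr^*E_\lambda\otimes Q$.

(1) The bundle $F_\lambda$ is a quotient of a sum of copies of $(E_\lambda\otimes L)\boxtimes\OO(1)$. Hence it is a quotient of a sum of copies of $L_0\boxtimes\OO(1)$.

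(2) The inclusion in \eqref{eq:Q} factors through $\OO_X\boxtimes\OO(1)^{\oplus2}$. This gives an exact sequence
$$
0\to E_\lambda\boxtimes\OO(2)\to F_\lambda\to(E_\lambda\otimes T\PP^s|_X)\boxtimes\OO(1)^{\oplus2}\to0.
$$
For $\lambda\in U_+$, the two outer terms are Nakano positive. So is $F_\lambda$, by Lemma \ref{lem:smooth} (2).

(3) Tensor \eqref{eq:Q} with $E_\lambda\boxtimes K_{\PP^1}$. The middle term then has no cohomology on the fibers of $\pr$. Hence $K_{\PP^1}\otimes F_\lambda$ has vanishing $H^1$ on the fibers, and
$$
\pr_*(K_{\PP^1}\otimes F_\lambda)\cong E_\lambda\otimes H^1(\PP^1,K_{\PP^1})\cong E_\lambda.
$$
The assertion follows from Lemma \ref{lem:direct} and Theorem \ref{thm:main} (3).
\end{proof}

\begin{remark}
By \cite[Section 4]{Ina22}, the equality $\mathscr E(h)=\OO(F_\lambda)$ holds if all Lelong numbers of $\det h$ are less than $2$. So for $\lambda\in U_0$, the bundle $F_\lambda$ satisfies the same kind of non-existence statement as $T\PP^n$ does there. If $\lambda$ has a conjugate in $U_+$, no algebraic vanishing theorem can prove this.
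\end{remark}

\section{Applications}\label{sec:appl}

Fix algebraic numbers $\lambda_+\in U_+$ and $\lambda_0\in U_0$ which are conjugate over $k_0$. Fix an automorphism $\sigma$ of $\C$ over $k_0$ with $\sigma(\lambda_+)=\lambda_0$. Conjugation by $\sigma$ preserves morphisms, dimensions of coherent cohomology groups and multiplier ideals of $\mathbb Q$-divisors. It also preserves the classes of ample, nef, semi-ample and pseudo-effective bundles.

\begin{proof}[Proof of Corollary \ref{cor:vanishing}]
We take $E=E_{\lambda_0}$. It is ample, because $E_{\lambda_+}$ is. Assertion (2) follows from Theorem \ref{thm:main} (3) and Lemma \ref{lem:seminorm} (4).

Assertion (1) is an algebraic property, so it suffices to prove it for $E_{\lambda_+}$. By Lemma \ref{lem:smooth} (3), the bundle $g^*E_{\lambda_+}^{\otimes j}$ has a smooth metric with curvature at least $2\omega$ in the sense of Nakano, for some K\"ahler form $\omega$ on $Y$. Since $L-\Delta$ is nef, $L$ has a singular metric with curvature at least $-\omega$ and with multiplier ideal $\mathscr J(\Delta)$. The product of these metrics is strictly Nakano positive. The vanishing now follows from the Nadel--Nakano theorem for a smooth Hermitian bundle twisted by a singular line bundle (\cite{deC98}, \cite[Theorem 1.5]{Ina22}).
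\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:origin}]
We take $E=E_{\lambda_+}$. Both assertions are algebraic properties, so it suffices to prove them for $E_{\lambda_0}$.

(1) Let $s:L\to g^*E_{\lambda_0}$ be non-zero, and give $L$ a semi-positive singular metric $h_L$. Then $\xi\mapsto|\xi\circ s|_{h_L^\star}$ is a non-zero plurisubharmonic seminorm on $g^*E_{\lambda_0}^\star$. This contradicts Theorem \ref{thm:main} (3) and Lemma \ref{lem:seminorm} (4).

(2) The sheaf $\mathscr F=g_*(K_{Y/X}\otimes L)$ is torsion-free, and hence locally free outside a finite set $Z$. Since $L$ has a smooth semi-positive metric, $\mathscr F|_{X\setminus Z}$ has a Griffiths semi-positive singular metric (\cite{PT18}, \cite[Theorem 21.1]{HPS18}). A non-zero morphism $\mathscr F\to E_{\lambda_0}$ would therefore give a non-zero plurisubharmonic seminorm on $E_{\lambda_0}^\star|_{X\setminus Z}$. By Lemma \ref{lem:seminorm} (3) it extends to $X$, which is a contradiction.
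\end{proof}

Finally, we pass to other dimensions and ranks.

\begin{proposition}\label{prop:cover}
Let $Z$ be a projective manifold of dimension $n\geq2$, and let $r\geq2$. There are a smooth finite cover $X'\to Z$ and a Nakano positive bundle $E'$ of rank $r$ on $X'$ with the following property. Some automorphism of $\C$ fixing a field of definition of $X'$ carries $E'$ to a bundle with no Griffiths semi-positive singular Hermitian metric.
\end{proposition}

\begin{proof}
Choose finite morphisms from $X\times\PP^{n-2}$ and from $Z$ to $\PP^n$. After composing one of them with a general automorphism of $\PP^n$, their fiber product is smooth of pure dimension $n$ \cite{Kle74}. A connected component $X'$ is finite and surjective over both factors. Let $E_\lambda'$ be the pull-back of $E_\lambda\boxtimes\OO(1)$ to $X'$.

For $\lambda\in U_+$, the bundle $E_\lambda'$ is Nakano positive by Lemma \ref{lem:smooth} (3). For $\lambda\in U_0$, its dual has no non-zero plurisubharmonic seminorm. Indeed, such a seminorm would descend to $X\times\PP^{n-2}$ by Lemma \ref{lem:seminorm} (4), and would be non-zero on some slice $X\times\{y\}$.

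Add $r-2$ copies of a fixed ample line bundle to $E_\lambda'$. The sum is Nakano positive for $\lambda\in U_+$. It has no Griffiths semi-positive singular metric for $\lambda\in U_0$, as we see by restricting the dual metric to the first summand. Everything is defined over a finitely generated field. Both $U_+$ and $U_0$ contain numbers which are transcendental over this field, and any two such numbers are conjugate over it.
\end{proof}

\section{Related problems}\label{sec:problems}

Our surface is a highly ramified cover, and Remark \ref{rem:base} shows that some restriction on the base is necessary.

\begin{question}
On which projective manifolds does every Nakano positive bundle acquire a non-zero section after a finite pull-back?
\end{question}

The bundles $E_\lambda$ have $c_1^2-2c_2<0$. In particular, they are not deformations of direct sums of ample line bundles, and they lie outside the stronger positivity class studied by Arapura \cite{Ara04}.

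\begin{question}
Is a general deformation of a direct sum of ample line bundles Nakano positive? Is every $F$-ample bundle Nakano positive?
\end{question}

Theorem \ref{thm:quot} uses a threefold, and it excludes only metrics with trivial multiplier sheaf.

\begin{question}
Is there a Nakano positive bundle whose conjugates are all Griffiths positive, while one of them has no Nakano semi-positive singular metric at all? Does Theorem \ref{thm:quot} have an analogue on a surface?
\end{question}

\end{document}
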